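\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ord}{ord}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
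\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ql}{\bar{\mathbb{Q}}_\ell}

\begin{document}
\title{The Local Langlands correspondence for $\GL_n$ via CM liftings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a shorter proof of the Local Langlands Correspondence for $\GL_n$ over
$p$-adic fields in the form established by Scholze, including its
characterization by traces on deformation spaces of $p$-divisible groups.

The Langlands--Kottwitz count of points and its stabilization are replaced by a
direct comparison of two Lefschetz formulas, one over $\CC$ and one modulo $p$,
whose terms are matched by lifting abelian varieties with complex
multiplication. The rest of the argument needs no types, no Bernstein center,
no newvectors and no numerical correspondence.
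\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper contains a short proof of the Local Langlands Correspondence for
$\GL_n$ over a $p$-adic field $F$, in the strong form given to it by Scholze,
\cite{Sch}.

Let $\cO$ be the ring of integers of $F$. Take an element $\tau$ of the Weil
group $W_F$ of degree $r\geq 1$, that is, lying over the $r$-th power of
geometric Frobenius, and a locally constant function $h$ on $\GL_n(\cO)$. The
traces of $\tau$ and $h$ on the nearby cycles of deformation spaces of
one-dimensional $p$-divisible groups define a function $\phi_{\tau,h}$ on
$\GL_n$ over the unramified extension of degree $r$. Let
$f_{\tau,h}\in C_c^\infty(\GL_n(F))$ be a function with matching orbital
integrals; the definitions are recalled in Section \ref{SecDef}. We prove
Theorem 1.2 of \cite{Sch}, which reads as follows.

\begin{thm}\label{Main}
{\rm (a)} To each irreducible smooth representation $\pi$ of $\GL_n(F)$
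corresponds exactly one semisimple representation $\rec(\pi)$ of $W_F$, of
dimension $n$, with
\[
\tr(f_{\tau,h}|\pi)=\tr(\tau|\rec(\pi))\tr(h|\pi)
\qquad\text{for all }\tau,h.
\]
Put $\sigma(\pi)=\rec(\pi)\otimes|\cdot|^{(n-1)/2}$.\footnote{This twist is
written $(\frac{1-n}2)$ in \cite{Sch}. Its sign is dictated by the unramified
case \eqref{Satake}.}

{\rm (b)} One has $\sigma(\pi)=\sigma(\pi_1)\oplus\dots\oplus\sigma(\pi_t)$
whenever $\pi$ is a subquotient of the normalized induction
$\pi_1\times\dots\times\pi_t$ of irreducible representations $\pi_i$.

{\rm (c)} On isomorphism classes, $\sigma$ is a bijection from the supercuspidal
representations of $\GL_n(F)$ to the irreducible representations of $W_F$ of
dimension $n$.

{\rm (d)} This bijection respects twists, central characters, duals, and the
$L$- and $\epsilon$-factors of pairs. It is therefore the standard
correspondence.
\end{thm}

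The correspondence was first established by Harris--Taylor, \cite{HT}, and
Henniart, \cite{He00}. Both proofs depend on Henniart's numerical theorem,
\cite{He88}. Scholze removed this dependence and added part (a); Li-Huerta,
\cite{LH}, carried his proof over to function fields. The construction of
Fargues--Scholze, \cite{FS}, is local, but they derive its properties for
$\GL_n$ by comparison with the known correspondence. Local proofs for $n=3,4$
are the subject of the recent preprints \cite{GL3}, \cite{GL4}. The proofs for
general $n$ known to us all compute the cohomology of certain unitary Shimura
varieties by classifying their points modulo $p$. In \cite{Sch} this is done by
extending the work of Kottwitz, \cite{Ko1}, \cite{Ko2}, to bad places, which
involves Honda--Tate theory, Kottwitz triples and their invariant,
pseudostabilization, and the Arthur--Selberg trace formula.

Our main change concerns this global step. What is needed is an identity of the
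shape
\begin{equation}\label{Shape}
n\tr(\tau\times h\times\cdots|H_\xi)=\tr(f_{\tau,h}\times\cdots|H_\xi)
\end{equation}
on the cohomology $H_\xi$ of the Shimura variety. Both sides are Lefschetz
numbers: the left side counts fixed points modulo $p$, and the right side counts
fixed points over $\CC$. We compare the two sets without classifying either. If
the Hecke operator has regular support at one auxiliary prime, all fixed points
have complex multiplication by an extension $M$ of degree $n$ of the reflex
field. A complex fixed point singles out one of the $n$ embeddings of $M$. For a
suitable embedding, reduction modulo $p$ is a bijection on isogeny classes, by
Serre--Tate and Lubin--Tate. The $n$ embeddings are conjugate under
$\Aut(\CC)$, so they contribute equally. This proves \eqref{Shape} and explains
the factor $n$. The model for the argument is Ihara's use, \cite{Ih}, of
Deuring's lifting theorem, \cite{Deu}, for the modular curve. CM liftings also
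appear in Honda--Tate theory and in \cite[Chapter V]{HT}, as tools for the
classification.

There are two further simplifications. First, the $f_{\tau,h}$ obey a Leibniz
rule for parabolic induction, so that (a) and (b) need only be checked on ring
generators. We take Speh representations as generators. They are components of
residual automorphic representations, whose Galois representations are
identified by the Chebotarev theorem. This replaces the argument of
\cite[Section 3]{Sch} with types, the Bernstein center and Kazhdan's density
theorem. Second, we let $\sigma(\pi)$ have rational multiplicities until the
last page, and prove surjectivity before injectivity. One short induction then
gives injectivity, irreducibility and integrality together. The analysis of the
Lubin--Tate tower through division algebras and newvectors,
\cite[Sections 4 and 11]{Sch}, becomes unnecessary.

Much is borrowed. The test functions, their behavior under induction, the use of
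purity to control inertia invariants, and the idea of proving bijectivity by
base change are Scholze's, \cite{Sch}, \cite{Sch2}. Speh representations were
globalized in \cite[Lemma VI.2.11]{HT}. Non-Galois automorphic induction is due
to Harris, \cite{Ha}, and its combination with Brauer's theorem and poles of
$L$-factors follows Henniart, \cite{He00}. We prove the versions that we need,
and quote no result from \cite{Sch} or \cite{Sch2}.

The deep results that we do quote are common to this proof and that of
\cite{Sch}. They are Drinfeld's deformation theory, the integral models of
\cite[Chapter III]{HT}, general theorems of \'etale cohomology, Rankin--Selberg
theory with Henniart's twisting argument, and automorphic base change for
$\GL_n$ and for unitary groups. The proofs of base change rest on the trace
formula and, for unitary groups, draw on Kottwitz's work; we do not simplify
them. Nothing is taken from Chapters IV, V or VII of \cite{HT}.

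The paper is arranged as follows. Sections \ref{SecDef}--\ref{SecInertia} are
local. Section \ref{SecSh} states the global inputs, and Section \ref{SecCount}
proves \eqref{Shape}. Galois representations are constructed in Section
\ref{SecGal}. Parts (a) and (b), with rational multiplicities, follow in Section
\ref{SecSpeh}. Sections \ref{SecInd} and \ref{SecEnd} finish the proof.

{\bf Notation.} Let $\varpi$ be a uniformizer of $F$ and $\kappa$ the residue
field, of order $q$. The unramified extensions of degree $r$ are $F_r$, $\cO_r$,
$\kappa_r$. We write $\breve F$, $\breve\cO$ for the completed maximal
unramified extension, $\sigma_F$ for its arithmetic Frobenius, and $C$ for an
algebraic closure of $\breve F$. Class field theory sends $\varpi$ to a
geometric Frobenius $\Frob$, so $|\tau|=q^{-r}$. Put $K_n=\GL_n(\cO)$, with
principal congruence subgroups $K(m)$. The groups $K_n$, $\GL_n(\cO_r)$ and
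$\ZZ_p^\times$ have volume $1$.

We fix a prime $\ell$ and an isomorphism $\Ql\cong\CC$, and $F$ always has
residue characteristic $p\neq\ell$. These choices are arbitrary, so we do not
need to know that $\phi_{\tau,h}$ is independent of them. Algebraic Hecke
characters are identified with $\ell$-adic Galois characters. Traces on
cohomology are alternating sums. Let $\mathcal{G}_F$ be the Grothendieck group
of $W_F$. A rational combination of irreducible representations is
\emph{effective} if its coefficients are nonnegative. Supercuspidal
representations are irreducible. For $\pi_0$ supercuspidal, the Speh
representation $Z(\pi_0,s)$ is the Langlands quotient of
$\pi_0|\cdot|^{(s-1)/2}\times\dots\times\pi_0|\cdot|^{(1-s)/2}$.

\section{Deformation spaces and the test function}\label{SecDef}

By a \emph{module} we mean a $\varpi$-divisible $\cO$-module: a $p$-divisible
group over an $\cO$-scheme, with an action of $\cO$ that induces the structural
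action on the Lie algebra. Heights are taken relative to $\cO$. Our modules are
\'etale or one-dimensional. Contravariant Dieudonn\'e theory classifies the
one-dimensional modules $H_\beta$ of height $n$ over $\kappa_r$ by the elements
\[
\beta\in\Omega_r=\GL_n(\cO_r)\,\mathrm{diag}(\varpi,1,\dots,1)\,\GL_n(\cO_r)
\]
up to $\sigma_F$-conjugation by $\GL_n(\cO_r)$. The Frobenius endomorphism $\Fr$
acts on the Dieudonn\'e module as
$N\beta=\beta\,\sigma_F(\beta)\cdots\sigma_F^{r-1}(\beta)$.

Let $H$ be a module of height $n$ over $\kappa_r$. Let $R_{H,m}$ be the complete
semilocal $\breve\cO$-algebra classifying deformations of $H_{\bar\kappa}$ with
a Drinfeld level structure $\eta$ defined on $(\cO/\varpi^m)^n$. Let
$\Psi^i_{H,m}$ be the space of global sections of the nearby cycles
$R^i\psi\,\Ql$ of $\Spf R_{H,m}$, and $\Psi^i_H=\varinjlim_m\Psi^i_{H,m}$. The
$\kappa_r$-structure of $H$ gives an action of $W_{F_r}$. We let $g\in K_n$ act
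through $\eta\mapsto\eta\circ{}^tg^{-1}$. This absorbs the passage from $h$ to
$h^\vee$ in \cite{Sch}, so that the test function is
\[
\phi_{\tau,h}(\beta)=\tr(\tau\times h|\Psi_{H_\beta})\quad(\beta\in\Omega_r),
\]
extended by zero to $\GL_n(F_r)$. We use the following classical facts.

(D1) The tower is Galois on the generic fibre, so
$\Psi_{H,m}=\Psi_H^{K(m)}$. If $H$ is connected and $m\geq1$, then $R_{H,m}$ is
a regular local ring, and $\eta$ takes every basis to a regular system of
parameters, \cite[Proposition 4.3]{Dr}, \cite[Section 2.1]{St}.

(D2) Write $H=H^0\times H^{\et}$, with $H^0$ connected of height $k$. Then
$\Spf R_{H,m}$ is a disjoint union, indexed by the kernel of $\eta$ over
$\bar\kappa$, which is a direct summand of rank $k$. Each piece is a formal
polydisc over $\Spf R_{H^0,m}\times\Spf R_{H^{\et},m}$,
\cite[Proposition 4.5]{Dr}, and so has the same nearby cycles,
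\cite[Lemma I.5.6]{HT}. With $P$ the block lower triangular group of type
$(k,n-k)$, this says
\[
\Psi^i_H=\Ind_{P(\cO)}^{K_n}\big(\Psi^i_{H^0}\otimes\Psi^0_{H^{\et}}\big).
\]

(D3) For connected $H$, the ring $R_{H,m}$ is a completed local ring of a scheme
of finite type over $\breve\cO$, \cite[Section 2]{St}. For any such scheme,
$\Psi_{H,m}$ is the stalk of its nearby cycles, \cite[Theorem 3.1]{Be}, and
hence is canonically the cohomology of $\Spec(R_{H,m}\otimes_{\breve\cO}C)$,
\cite[Section 6.6]{Fu1}. In particular it is finite-dimensional and inertia
acts continuously. An open subgroup of $\Aut(H_{\bar\kappa})$ acts trivially on
it, \cite[Corollary 4.5]{Be}, \cite[Lemma II.2.8]{HT}. By (D2), these statements
extend to all $H$.

\begin{lem}
The function $\phi_{\tau,h}$ lies in $C_c^\infty(\GL_n(F_r))$.
\end{lem}

\begin{proof}
The set $\Omega_r$ is compact and open. Fix $\beta\in\Omega_r$. The map
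$g\mapsto g^{-1}\beta\sigma_F(g)\beta^{-1}$ on $\GL_n(\breve F)$ is analytic
over $F$, with derivative $X\mapsto\beta\sigma_F(X)\beta^{-1}-X$ at $1$. The
derivative is surjective, as Frobenius minus one is surjective on every
isocrystal over $\bar\kappa$. By successive approximation, each $\beta'$ near
$\beta$ is $g^{-1}\beta\sigma_F(g)$ with $g$ near $1$. Such a $g$ identifies
$H_\beta$ and $H_{\beta'}$ over $\bar\kappa$, and the two descent data differ by
the automorphism $g\,\sigma_F^r(g)^{-1}$. For fixed $m$ and $g$ near enough to
$1$, this acts trivially on $\Psi_{H_\beta,m}$ by (D3).
\end{proof}

So there is a function $f_{\tau,h}\in C_c^\infty(\GL_n(F))$ whose orbital
integral at a regular semisimple $\gamma$ is the twisted orbital integral of
$\phi_{\tau,h}$ at $\beta$ if $\gamma$ is conjugate to $N\beta$, and is zero if
$\gamma$ is not a norm. The $\sigma_F$-conjugacy class of $\beta$ in
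$\GL_n(F_r)$ is determined by $\gamma$; see \cite[I.1.1, I.3.1]{AC}. Cutting the
twisted orbital integral into cosets of $\GL_n(\cO_r)$ gives
\begin{equation}\label{Mass}
O_\gamma(f_{\tau,h})=\sum_H\frac{\tr(\tau\times h|\Psi_H)}{\vol(\Aut H)}.
\end{equation}
Here $H$ runs over the isomorphism classes of one-dimensional modules over
$\kappa_r$ whose Frobenius has the characteristic polynomial of $\gamma$, and
$\Aut H$ is viewed in $F[\gamma]^\times$.

\emph{The same sum over \'etale modules equals $O_\gamma(h)$.} Indeed, an
\'etale module is a lattice with an automorphism, and $\Psi_H$ is the space of
smooth functions on its bases. If $g$ is the matrix of $\Fr$ on the dual of the
Tate module, then $\tr(\tau\times h|\Psi_H)=\int_{K_n}h(k^{-1}gk)\,dk$.

For $h=1_{K_n}$ we have $\phi_{\tau,h}=1_{\Omega_r}$, since $R_{H,0}$ is
formally smooth. By the fundamental lemma, \cite[I.4.5]{AC}, an unramified $\pi$
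with Satake parameters $\alpha_i$ satisfies
\begin{equation}\label{Satake}
\tr(f_{\tau,1_{K_n}}|\pi)=q^{r(n-1)/2}(\alpha_1^r+\dots+\alpha_n^r).
\end{equation}

\begin{definition}
A virtual representation $\pi$ of $\GL_n(F)$ of finite length \emph{has
parameter} $\sigma\in\mathcal{G}_F\otimes\QQ$ if, for all $h$ and all $\tau$ of
degree $r\geq1$,
\[
\tr(f_{\tau,h}|\pi)=q^{r(n-1)/2}\tr(\tau|\sigma)\tr(h|\pi).
\]
\end{definition}

An irreducible $\pi$ has at most one parameter. Indeed, $\tr(\tau|\sigma)$ is
determined in positive degree. Some element $z$ of positive degree acts by a
scalar on each constituent of $\sigma$, so $\tr(\tau z^k|\sigma)$ is a sum of
exponentials in $k$, and is determined by its values for large $k$. Also, if
$\pi$ has parameter $\sigma$ and $\chi$ is unramified, then $\pi\otimes\chi$ has
parameter $\sigma\otimes\chi$, because \eqref{Mass} vanishes unless $\det\gamma$
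has valuation $r$. We will use this to ignore unramified twists.

\section{A Leibniz rule for the test function}

\begin{prop}\label{Leibniz}
If $\pi_1$ and $\pi_2$ have parameters $\sigma_1$ and $\sigma_2$, then
$\pi_1\times\pi_2$ has parameter $\sigma_1+\sigma_2$.
\end{prop}

\begin{proof}
Write $\Theta_\pi$ for the character of $\pi$, and put
$J_\gamma=|D(\gamma)|^{1/2}O_\gamma$, where
$D(\gamma)=\prod_{i\neq j}(1-\lambda_i/\lambda_j)$ in terms of the eigenvalues
of $\gamma$. Let $f^P$ be the normalized constant term of $f$ along a block
lower triangular group $P$ of type $(a,b)$, averaged over $K_n$. The usual
descent formulas, cf.\ \cite{vD}, are
\begin{equation}\label{Descent}
\Theta_{\pi_1\times\pi_2}(f)=(\Theta_{\pi_1}\otimes\Theta_{\pi_2})(f^P),\qquad
J_{\gamma_1\oplus\gamma_2}(f)=(J_{\gamma_1}\otimes J_{\gamma_2})(f^P).
\end{equation}
For invariant distributions $A_1$ on $K_a$ and $A_2$ on $K_b$, put
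$(A_1\times A_2)(h)=(A_1\otimes A_2)(h^P)$. This product is associative, and on
characters it is induction from $P(\cO)$ to $K_n$. For $A=J_\gamma$ or
$\Theta_\pi$, let $A^\tau$ be the distribution
$h\mapsto q^{-r(n-1)/2}A(f_{\tau,h})$ on $K_n$.

Decompose a regular semisimple $\gamma$ as $\gamma^0\oplus\gamma^{\et}$, where
$\gamma^{\et}$ collects the eigenvalues that are units. A module $H$ in
\eqref{Mass} is canonically $H^0\times H^{\et}$, and the two Frobenius
endomorphisms correspond to $\gamma^0$ and $\gamma^{\et}$. As $\End(H^0)$ is an
order in a division algebra, $J^\tau_\gamma=0$ unless $F[\gamma^0]$ is a field
and $\det\gamma^0$ has valuation $r$. In that case, if $\gamma^0$ has size $k$,
then
\[
|D(\gamma)|=q^{r(n-k)}|D(\gamma^0)|\,|D(\gamma^{\et})|.
\]
So (D2), \eqref{Mass} and its \'etale analogue give
$J^\tau_\gamma=J^\tau_{\gamma^0}\times J_{\gamma^{\et}}$. It follows that
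\begin{equation}\label{LeibnizOrb}
J^\tau_{\gamma_1\oplus\gamma_2}
=J^\tau_{\gamma_1}\times J_{\gamma_2}+J^\tau_{\gamma_2}\times J_{\gamma_1}
\end{equation}
whenever $\gamma_1\oplus\gamma_2$ is regular. To see this, note that
$J_{\gamma_i}$ vanishes on $K_{n_i}$ if $\gamma_i$ has a nonunit eigenvalue, and
that $J^\tau_{\gamma_i}$ vanishes if it has none. If both or neither of the
$\gamma_i$ have one, all three terms are zero. If only $\gamma_1$ has one, both
sides are $J^\tau_{\gamma_1^0}\times J_{\gamma_1^{\et}}\times J_{\gamma_2}$; the
remaining case is symmetric.

The Weyl integration formula writes
$\Theta_{\pi_i}=\int J_{\gamma_i}\,d\mu_i(\gamma_i)$, and then
$\Theta_{\pi_1\times\pi_2}=\iint J_{\gamma_1\oplus\gamma_2}\,d\mu_1\,d\mu_2$ by
\eqref{Descent}. Integrating \eqref{LeibnizOrb}, we get
\[
\Theta^\tau_{\pi_1\times\pi_2}
=\Theta^\tau_{\pi_1}\times\Theta_{\pi_2}+\Theta^\tau_{\pi_2}\times\Theta_{\pi_1}
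=\tr(\tau|\sigma_1)\,\Theta_{\pi_1\times\pi_2}
+\tr(\tau|\sigma_2)\,\Theta_{\pi_2\times\pi_1}.
\]
The last two characters are equal.
\end{proof}

\section{Inertia invariants}\label{SecInertia}

The next proposition is Scholze's, \cite[Section 12]{Sch}. Its proof needs only
a small part of the computation in \cite{Sch2}.

\begin{prop}\label{Inertia}
Let $n\geq2$, and let $\pi$ be a supercuspidal representation of $\GL_n(F)$ with
parameter $\sigma$. Then no unramified character occurs in $\sigma$.
\end{prop}

\begin{proof}
Fix $r\geq1$, and $m\geq1$ with $\pi^{K(m)}\neq0$. We first show that the average
\[
c=\int_{\Frob^rI_F}\tr(\tau|\Psi_{H,m})\,d\tau
\]
over a coset of inertia is the same for all connected $H$ of height $n$ over
$\kappa_r$.

At each point of $S=\Spec R_{H,m}$, the kernel of $\eta$ is a direct summand
$\Lambda$ of $(\cO/\varpi^m)^n$. This stratifies $S$, and the stratum
$\Lambda=0$ is the generic fibre. Let $t(\Lambda)$ be the trace of $\Frob^r$ on
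the cohomology with supports in the stratum of $\Lambda$. By (D1), the closed
subscheme $\eta|_\Lambda=0$ is regular of codimension
$k=\mathrm{rk}\,\Lambda$. By absolute purity, \cite{Fu2}, the cohomology with
supports in it is $\Ql(-k)[-2k]$. By descending induction on $\Lambda$, all
these cohomology groups are finite-dimensional, and
\[
\sum_{\Lambda'\supset\Lambda}t(\Lambda')=q^{r\,\mathrm{rk}\,\Lambda}.
\]
These equations determine $t(0)$ and do not involve $H$. But $t(0)$ is the trace
on $R\Gamma(I_F,\Psi_{H,m})$ by (D3), and this is $(1-q^r)c$. Indeed, an
irreducible representation $U$ of $W_{F_r}$ has no $I_F$-cohomology if it is
ramified, and has $H^0=U$, $H^1=U(-1)$ otherwise.

The character of $\pi$ vanishes at the regular elements that are not compact
modulo the center, \cite{De}. At the other regular elements, only connected $H$
occur in \eqref{Mass}. If $e$ is the idempotent of $K(m)$, the Weyl integration
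formula therefore gives
\[
\int_{\Frob^rI_F}\tr(f_{\tau,e}|\pi)\,d\tau=c\,\tr(f_{\Frob^r,1_{K_n}}|\pi).
\]
Since $\pi$ has a parameter, the right side is a multiple of
$\dim\pi^{K_n}=0$. The left side is a nonzero multiple of
$\tr(\Frob^r|\sigma^{I_F})$. As $r$ was arbitrary, $\sigma^{I_F}=0$.
\end{proof}

\section{Shimura varieties and base change}\label{SecSh}

This section only recalls known results. Let $\FF=\FF_0\KK\subset\CC$, where
$\FF_0$ is totally real of even degree and $\KK$ is imaginary quadratic, and let
$c$ be complex conjugation. A finite place of $\FF$ is \emph{split} if the prime
below it splits in $\KK$. Fix a split place $x$.

By \cite[Section I.7]{HT} there are a central division algebra $B$ of degree $n$
over $\FF$, split outside $x,x^c$, a positive involution of the second kind on
$B$, and a compatible alternating form on $V=B$, with the following properties.
The group $\G/\QQ$ of $B$-linear similitudes of $V$ is quasisplit at the primes
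that do not split in $\KK$. Its signature is $(1,n-1)$ at $\FF\subset\CC$, and
$(0,n)$ at the other embeddings extending $\KK\subset\CC$.

Let $w\neq x,x^c$ be split, over the place $u$ of $\KK$ and the prime $p$, and
put $F=\FF_w$. Then
\[
\G(\A_f)=\GL_n(F)\times\QQ_p^\times\times G^w,\qquad
G^w=\prod_{v|u,\ v\neq w}(B_v^{\mathrm{op}})^\times\times\G(\A_f^p).
\]
The second coordinate is the multiplier. In keeping with Section \ref{SecDef},
the first is the inverse transpose of the action on $F^n$, where
$V_w\cong(F^n)^n$ by Morita equivalence.

The following facts are in \cite[Chapter III]{HT}; see also
\cite[Section 2]{TY}.

(S1) For small $K\subset\G(\A_f)$ there is a smooth projective variety
$X_K/\FF$, whose complex points form a finite union of quotients of the ball of
dimension $n-1$. It classifies, up to isogeny, polarized abelian varieties $A$
with a compatible $B$-action and a $K$-orbit of $B$-linear similitudes $\eta$
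from $V\otimes\A_f$ to the rational Tate module. One requires that the part
$\mathrm{Lie}^+A$ of the Lie algebra on which $\KK$ acts by the structure map
has rank $n$, and that $\FF$ acts on it by the structure map. Here and below, an
\emph{isogeny} is a $B$-linear quasi-isogeny preserving the polarization up to
a positive rational factor.

(S2) An irreducible algebraic representation $\xi$ of $\G$ defines an
$\ell$-adic local system $\mathcal{L}_\xi$, and
\[
H^i_\xi=\varinjlim_K H^i(X_{K,\bar\FF},\mathcal{L}_\xi)
=\bigoplus_{\pi_f}\pi_f\otimes W^i(\pi_f).
\]
At almost all places, the Galois representation $W^i(\pi_f)$ is unramified and
pure of weight $i+w(\xi)$, for an integer $w(\xi)$. We say that $\pi_f$
\emph{occurs} if some $W^i(\pi_f)$ is nonzero.

(S3) Let $p\neq\ell$ and $K=K(m)\times\ZZ_p^\times\times K^w$, where $K^w$ is a
product of principal congruence subgroups above $u$ and a small subgroup of
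$\G(\A_f^p)$. Then $X_K$ has a projective model $\cX_m$ over $\cO$. Where $p$ is
nilpotent, $A[w^\infty]=H^n$ for a one-dimensional module $H$ of height $n$,
the other $A[v^\infty]$ with $v|u$ are \'etale, and $A[(u^c)^\infty]$ is dual to
$A[u^\infty]$. By the Serre--Tate theorem, deforming a point of $\cX_0$ is the
same as deforming $H$. The finite map $\cX_m\to\cX_0$ classifies Drinfeld level
structures on $H$. The sheaf $\mathcal{L}_\xi$ extends to $\cX_0$, and the Hecke
correspondences away from $p$ extend to finite \'etale ones.

\begin{definition}
An automorphic representation $\Pi$ of $\GL_n(\A_\FF)$ is \emph{relevant} if it
lies in the discrete spectrum, $\Pi^\vee\cong\Pi^c$, $\Pi_\infty$ has the
infinitesimal character of an algebraic representation, and $\Pi_x$ is
square-integrable or a Speh representation.
\end{definition}

At a complex place the infinitesimal character is then
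$(a_1,\dots,a_n;-a_1,\dots,-a_n)$, with distinct \emph{exponents}
$a_i\in\frac{n-1}2+\ZZ$. Being unitary, $\Pi_\infty$ is cohomological,
\cite{En}. Let $\theta$ be an algebraic Hecke character of $\KK$. We say that
$\pi_f$ \emph{transfers} to $(\Pi,\theta)$ if, for each $w|u|p$ as above, its
components on $\GL_n(\FF_w)$ and $\QQ_p^\times$ are $\Pi_w$ and $\theta_u$.

\begin{thm}[Clozel]\label{Clozel}
{\rm (i)} If $\pi_f$ occurs in $H_\xi$, it transfers to some $(\Pi,\theta)$ with
$\Pi$ relevant. Up to sign, the exponents of $\Pi$ are given by the
infinitesimal character of $\xi$ on the unitary groups at infinity. If the
component of $\pi_f$ at $x$ has supercuspidal Jacquet--Langlands transfer, then
$\Pi_x$ is supercuspidal.

{\rm (ii)} If $\Pi$ is relevant, some $\pi_f$ occurring in some $H_\xi$
transfers to $(\Pi,\theta)$, and $\theta$ can be taken unramified at any given
split place $u$.

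{\rm (iii)} Two representations that occur in $H_\xi$ and agree at almost all
primes agree at all primes that split in $\KK$.
\end{thm}

This is the base change of \cite{Cl}, \cite{CL}, combined with the global
Jacquet--Langlands correspondence. We use it in the form of
\cite[VI.1.1, VI.2.1, VI.2.9, VI.2.10]{HT}; for (iii) see also
\cite[Lemma 2.1]{TY}. Our coordinate at $w$ replaces $\Pi$ by its dual, which
does not affect the statement.

We also need base change for $\GL_n$ along a cyclic extension of prime degree,
\cite[I.6, III.4--III.6]{AC}. Let $\Delta$ be the group of characters of the
Galois group.

(B1) Local base change $\pi\mapsto\pi_E$ is compatible with supercuspidal
supports. If $\pi$ is supercuspidal, $\pi_E$ is the product of the distinct
members of one Galois orbit of supercuspidals. The orbit determines $\pi$ up to
twist by $\Delta$. It has one member if and only if no nontrivial
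$\delta\in\Delta$ fixes $\pi$.

(B2) A cuspidal $\Pi$ has a base change $\Pi_\EE$, induced from cuspidal
representations and compatible with local base change at every place. A
Galois-invariant cuspidal $\Pi'$ is the base change of a cuspidal $\Pi$, unique
up to twist by $\Delta$. A non-invariant cuspidal $\Pi'$ has a cuspidal
automorphic induction $\Pi$. Its Satake parameters are induced from those of
$\Pi'$ at almost all places, and $\Pi_\EE$ is the product of the conjugates of
$\Pi'$.

\section{Matching fixed points by CM liftings}\label{SecCount}

Fix $w|u|p$ as above with $p\neq\ell$, and an isomorphism of $\FF$-algebras
$C\cong\CC$. Fix a prime $y\neq p$ that splits in $\KK$ and is not below $x$.
Call an element of $G^w$ \emph{regular} if its component at $y$ is regular
semisimple.

\begin{thm}\label{Count}
Let $f^w\in C_c^\infty(G^w)$ be the product of the idempotent of a principal
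congruence subgroup above $u$ and a function on $\G(\A_f^p)$. If $f^w$ is
supported on regular elements, then
\[
n\tr(\tau\times h\times 1_{\ZZ_p^\times}\times f^w|H_\xi)
=\tr(f_{\tau,h}\times 1_{q^{-r}\ZZ_p^\times}\times f^w|H_\xi).
\]
\end{thm}

By linearity we may take $f^w=1_{K^wgK^w}/\vol(K^w)$, with $g\in\G(\A_f^p)$ and
$K^w$ small.

Let $k$ be $\CC$ or $\bar\kappa$. A \emph{CM pair} $(A,\gamma)$ over $k$
consists of the polarized abelian variety with $B$-action underlying a $k$-point
of $\cX_0$, and a self-isogeny $\gamma$ whose class in $G^w$ is regular. This
conjugacy class is defined by any level structure $\eta$. We take CM pairs up to
isogeny.

The algebra $\End_B(A)\otimes\QQ_y$ embeds in $\End_B(V)\otimes\QQ_y$. Hence
regularity implies that $M=\FF[\gamma]$ is \'etale of degree $n$ over $\FF$, and
is the commutant of $\gamma$ in $\End_B(A)\otimes\QQ$. The Rosati involution
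preserves $M$; being positive, it is complex conjugation. So the self-isogenies
of $(A,\gamma)$ are the rational points of the torus
\[
T=\{t\in M^\times\mid t\bar t\in\mathbb{G}_m\},\qquad
T(\A_f)=M_w^\times\times\QQ_p^\times\times T^w,
\]
where $M_w=M\otimes_\FF F$, and $T^w$ is the centralizer of $\gamma$ in $G^w$.
Let $Q\in\FF[X]$ be the minimal polynomial of $\gamma$. It determines $M$, $T$,
and the class $\gamma_w\in\GL_n(F)$ of multiplication by $\gamma^{-1}$ on $M_w$.
Fix Haar measures on $M_w^\times$ and $T^w$ for each $Q$, and put
\[
m(A,\gamma)=\vol\big(T(\QQ)\backslash T(\A_f)\big)\,
1_{q^{-r}\ZZ_p^\times}(\gamma\bar\gamma)\,O_\gamma(f^w)\tr\xi(\gamma).
\]
This weight depends only on $Q$ and on the class of $\gamma$ in $G^w$.

We use the following remark twice. Let $T(\A_f)$ act on a set with compact open
stabilizers, and let $T(\QQ)$ act freely. Then the orbit of a point $z$ splits
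into
\begin{equation}\label{Orbits}
\vol\big(T(\QQ)\backslash T(\A_f)\big)\big/\vol(\mathrm{Stab}\,z)
\end{equation}
orbits of $T(\QQ)$.

\begin{lem}\label{CharZero}
The right side of Theorem \ref{Count} is the sum of
$O_{\gamma_w}(f_{\tau,h})\,m(A,\gamma)$ over the CM pairs over $\CC$.
\end{lem}

\begin{proof}
Write the test function as a combination of functions
$f=1_{Kg'K}/\vol(K)$ with regular support. A fixed point of the corresponding
Hecke correspondence on $X_K(\CC)$ is an isogeny class of triples
$(A,\eta K,\gamma)$ with $\eta^{-1}\gamma\eta\in Kg'K$. Near it, the
correspondence is the graph of $\gamma$ acting on the ball. The eigenvalues on
the tangent space are ratios of distinct roots of $Q$. So the fixed point is
transversal, and its index is $1$ since the map is holomorphic. Its term in the
topological Lefschetz formula is $\tr\xi(\gamma)$.

The fixed points belonging to one pair $(A,\gamma)$ are the $T(\QQ)$-orbits on
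the set of $\eta K$ with $\eta^{-1}\gamma\eta\in Kg'K$. By \eqref{Orbits} their
number is $\vol(T(\QQ)\backslash T(\A_f))\,O_\gamma(f)$. Finally, the components
of $\gamma$ in $\GL_n(F)$ and $\QQ_p^\times$ are $\gamma_w$ and
$\gamma\bar\gamma$.
\end{proof}

Write $M_w=\prod_{\mathfrak p}M_{\mathfrak p}$ as a product of fields. Call a
one-dimensional module of height $n$, taken up to isogeny and equipped with a
faithful action of $M_w$, an \emph{$M_w$-module}. The module $H$ of a CM pair is
an example.

\begin{lem}\label{LT}
{\rm (i)} An $M_w$-module $H=\prod H_{\mathfrak p}$ over $\bar\kappa$ has exactly
one factor that is not \'etale, and this factor is connected. Its index, the
\emph{distinguished place}, determines $H$. The automorphism group of $H$ is
$M_w^\times$.

{\rm (ii)} Let $\nu:M_w\to M_{\mathfrak p}\to C$ be a homomorphism of
$F$-algebras, and let $\cO'$ be the ring of integers of a finite extension of
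$\breve F$ containing its image. Then reduction is an equivalence from the
$M_w$-modules over $\cO'$ on whose Lie algebra $M_w$ acts through $\nu$, to the
$M_w$-modules over $\bar\kappa$ with distinguished place $\mathfrak p$.
\end{lem}

\begin{proof}
Over either base, after an isogeny the maximal order $\prod\cO_{\mathfrak p}$
acts. The height of $H_{\mathfrak p}$ is a positive multiple of
$[M_{\mathfrak p}:F]$, and the heights add up to $n$. So each $H_{\mathfrak p}$
has height $1$ relative to $\cO_{\mathfrak p}$, and is connected or \'etale.
Exactly one has dimension $1$. Over $\bar\kappa$, the residue field of
$\cO_{\mathfrak p}$ acts on its Lie algebra through some $\kappa$-embedding.
Passing to an isogenous Frobenius twist $H_{\mathfrak p}^{(q^i)}$, we can make
this any prescribed $\kappa$-embedding, for instance the reduction of $\nu$.

Now $H_{\mathfrak p}$ is a Lubin--Tate group, that is, a formal
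$\cO_{\mathfrak p}$-module of height $1$. Over $\bar\kappa$ there is only one,
its endomorphism ring is $\cO_{\mathfrak p}$, and it has a unique deformation to
$\cO'$, \cite[Propositions 1.7 and 4.2]{Dr}. The same three statements are clear
for the \'etale factors.
\end{proof}

\begin{lem}\label{CharP}
The trace on the left side of Theorem \ref{Count} is the sum of
$O_{\gamma_w}(f_{\tau,h})\,m(A,\gamma)$ over those CM pairs over $\bar\kappa$
whose distinguished place is the only place of $M$ above $w$ at which $\gamma$
is not a unit.
\end{lem}

\begin{proof}
Choose $m$ such that $h$ is $K(m)$-invariant. By proper base change, the
cohomology at level $m$ is that of $\cX_{0,\bar\kappa}$ with coefficients in
$\mathrm{pr}_*R\psi\,\Ql\otimes\mathcal{L}_\xi$, where
$\mathrm{pr}:\cX_m\to\cX_0$. Our operator comes from a cohomological
correspondence on this complex, supported on the composite of the Hecke
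correspondence with the $q^r$-Frobenius. The scheme is proper and the Hecke
correspondence is \'etale. So for every $r\geq1$ the fixed points are finite in
number, and the trace is the sum of the traces on their stalks,
\cite[Theorem 2.3.2]{Va}.

A fixed point is a point $(A,\eta K^w)$ together with an isogeny
$j:A^{(q^r)}\to A$, inducing an isomorphism of $p$-divisible groups, such that
$\gamma=(j\circ\Fr)^{-1}$ satisfies $\eta^{-1}\gamma\eta\in K^wgK^w$. Here
$\Fr:A\to A^{(q^r)}$ is the relative Frobenius. The map $j$ descends $H$ to
$\kappa_r$, with Frobenius endomorphism $\gamma^{-1}$. By (S3) the completion of
$\cX_m$ above the point is $\Spf R_{H,m}$, and the correspondence acts on it
through this descent datum. By (D3) the local term is
$\tr(\tau\times h|\Psi_H)\tr\xi(\gamma)$.

Now fix the pair $(A,\gamma)$. A point of $\cX_0$ with an isogeny to $A$ is given
by three independent choices: a module $H'$ with a quasi-isogeny to $H$, a
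scaling of the polarization in $\QQ_p^\times/\ZZ_p^\times$, and a coset
$\eta K^w$. The part above $u^c$ is then determined by duality. So the fixed
points belonging to $(A,\gamma)$ are the $T(\QQ)$-orbits on the set of such
triples for which
\[
\gamma^{-1}\Fr^{-1}:H'^{(q^r)}\xrightarrow{\ \sim\ }H',\qquad
\gamma\bar\gamma\in q^{-r}\ZZ_p^\times,\qquad
\eta^{-1}\gamma\eta\in K^wgK^w.
\]
By \eqref{Orbits}, they contribute
\[
m(A,\gamma)\sum_{H'}\frac{\tr(\tau\times h|\Psi_{H'})}{\vol(\Aut H')},
\]
where $H'$ runs over the $M_w^\times$-orbits of solutions of the first
condition. By Lemma \ref{LT}(i), these orbits are the isomorphism classes of
modules over $\kappa_r$ that have Frobenius polynomial equal to that of
$\gamma_w$ and the same distinguished place as $H$. Frobenius is a unit exactly
on the \'etale factors. So the sum is empty unless the pair satisfies the
condition of the lemma. If it does, the requirement on the distinguished place
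of $H'$ is automatic, and the sum is \eqref{Mass}.
\end{proof}

Fix a separable polynomial $Q$ of degree $n$, and put $M=\FF[X]/(Q)$. For a
complex CM pair with polynomial $Q$, the space $\mathrm{Lie}^+A$ is the simple
module of $B\otimes_\FF\CC$. So $M$ acts on it through one of the $n$
homomorphisms of $\FF$-algebras $\nu:M\to\CC\cong C$. Let $S_\nu$ be the set of
these pairs. Let $\bar S_{\mathfrak p}$ be the set of CM pairs over $\bar\kappa$
with polynomial $Q$ and distinguished place $\mathfrak p$.

\begin{lem}\label{Lift}
{\rm (i)} If $\nu$ induces the place $\mathfrak p$, reduction is a bijection
$S_\nu\to\bar S_{\mathfrak p}$ preserving the weights $m(A,\gamma)$.

{\rm (ii)} Any two of the sets $S_\nu$ are in a bijection preserving the
weights.
\end{lem}

\begin{proof}
(i) A CM pair over $C$ is defined over a finite extension of $\breve F$. It
extends over the ring of integers $\cO'$, as $\cX_0$ is proper. So reduction is
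defined, and it preserves the class of $\gamma$ in $G^w$.

Consider two $\cO'$-points of $\cX_0$ and an isogeny between their reductions.
If it lifts on $H$, then it lifts. Indeed, it lifts on the \'etale parts above
$u$, hence above $u^c$ by duality, and hence on the abelian schemes by the
Serre--Tate theorem and Grothendieck's existence theorem. With Lemma
\ref{LT}(ii), this proves injectivity.

Given a pair in $\bar S_{\mathfrak p}$, Lemma \ref{LT}(ii) provides a module over
$\cO'$ of type $\nu$ whose reduction is $M_w$-linearly isogenous to $H$.
Changing $A$ by an isogeny at $w$ and $w^c$, we may assume that it is a
deformation of $H$. By (S3) it defines an $\cO'$-point of $\cX_0$. The isogeny
$\gamma$ lifts on $H$, so it lifts. This proves surjectivity.

(ii) Suppose that some $S_\nu$ contains a pair $(A,\gamma)$. Then $M$ embeds in
$\End_B(H_1(A,\QQ))\cong B^{\mathrm{op}}$, so $M$ is a field. Therefore
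$\Aut(\CC/\FF)$ permutes the $\nu$ transitively. Conjugation by
$\alpha\in\Aut(\CC/\FF)$ maps $S_\nu$ bijectively to $S_{\alpha\nu}$. It induces
a similitude of Tate modules commuting with $B$ and $\gamma$, and so preserves
the class of $\gamma$ in $G^w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Count}]
We compare the terms with a given $Q$ in Lemmas \ref{CharZero} and \ref{CharP}.
We may assume $O_{\gamma_w}(f_{\tau,h})\neq0$. By \eqref{Mass} and Lemma
\ref{LT}(i), $\gamma$ is then a nonunit at exactly one place $\mathfrak p$ above
$w$. It remains to see that
\[
n\sum_{\bar S_{\mathfrak p}}m(A,\gamma)=\sum_\nu\sum_{S_\nu}m(A,\gamma),
\]
and this is Lemma \ref{Lift}.
\end{proof}

\section{Construction of Galois representations}\label{SecGal}

\begin{thm}\label{Galois}
Let $\Pi$ be relevant. There is an effective rational combination $R(\Pi)$ of
$\ell$-adic representations of $\Gal(\bar\FF/\FF)$, of dimension $n$, such that
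$\Pi_w$ has parameter $R(\Pi)|_{W_{\FF_w}}\otimes|\cdot|^{(n-1)/2}$ for every
split $w\nmid\ell$ other than $x,x^c$.
\end{thm}

\begin{proof}
Choose $\pi_f$, $\xi$, $\theta$ by Theorem \ref{Clozel}(ii), and put
$W=\sum(-1)^iW^i(\pi_f)\otimes\theta$. Let $w|u|p$ be such that $\theta_u$ is
unramified, and fix $\tau$ and $h$.

We choose $f^w$ as follows. At the other places above $u$, take an idempotent
that does not kill $\pi_f$. At $y$, take a function with regular semisimple
support and nonzero trace on $\pi_y$; it exists because characters are locally
integrable functions. Only finitely many $\pi_f'$ occur in $H_\xi$ at a given
level. So away from $p$ and $y$ we can take a function with trace $1$ on
$\pi_f^{p,y}$ and trace $0$ on all other $\pi_f'^{\,p,y}$ that could contribute.
By Theorem \ref{Clozel}(iii), only $\pi_f$ survives in Theorem \ref{Count}. Since
$\theta(\tau)=\theta_u(q^r)$, we obtain
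\begin{equation}\label{Isolated}
n\tr(\tau|W)\tr(h|\Pi_w)=\dim W\cdot\tr(f_{\tau,h}|\Pi_w).
\end{equation}

For almost all split $w$, this and \eqref{Satake} show that each Frobenius
eigenvalue has a multiplicity in $nW$ that is a nonnegative multiple of
$\dim W$. By (S2), eigenvalues from different degrees cannot cancel. Hence
$(-1)^i\dim W>0$ whenever $W^i(\pi_f)\neq0$. So $R(\Pi)=nW/\dim W$ is defined and
effective, and \eqref{Isolated} is the assertion at $w$. By \eqref{Satake} and
the Chebotarev theorem, $R(\Pi)$ is independent of the choices. Since $\theta$
can be taken unramified at any given $u$, the theorem follows.
\end{proof}

Split places have density one, so $R(\Pi)$ is determined by the Satake
parameters of $\Pi$ at almost all of them. To apply the theorem, we need to embed
local data into global data.

\begin{lem}\label{Fields}
{\rm (i)} Let $L/F$ be a finite Galois extension. There are a field $\FF$ as in
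Section \ref{SecSh}, a Galois CM extension $\LL/\FF$, and two split places $w$,
$x$ over the same place of $\KK$, such that each has a single place of $\LL$
above it, with completion $L/F$.

{\rm (ii)} Let $\EE$ be a CM field, and $S$ a finite set of finite places with
$S\cap S^c=\emptyset$. There is a unitary Hecke character $\chi$ of $\EE$ with
$\chi\chi^c=1$, with any prescribed restrictions to $\cO_v^\times$ for $v\in S$,
and with components $(z/\bar z)^{a_v}$ at infinity, for any prescribed $a_v$
that lie all in $\ZZ$ or all in $\frac12+\ZZ$.
\end{lem}

\begin{proof}
(i) By Krasner's lemma and weak approximation, $F$ contains a dense totally real
number field, and $L$ is generated by a root of a polynomial over it whose
splitting field $\LL_0\subset L$ is totally real. Let $\FF_0=\LL_0\cap F$ be the
decomposition field. Adjoin to both fields a real quadratic field not contained
in $\LL_0$ and an imaginary quadratic field, in each of which $p$ splits.

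(ii) Let $U$ be the norm one torus of $\EE$ over its real subfield $\EE_0$. The
compact group $U_\infty\times\prod_S\cO_v^\times$ injects into the compact group
$U(\EE_0)\backslash U(\A_{\EE_0})$, so its characters extend. Composing with
$a\mapsto a/a^c$ settles the integral case. For the other case, multiply by a
unitary Hecke character extending the quadratic character of $\EE/\EE_0$.
\end{proof}

\begin{lem}\label{Globalize}
Let $w\neq x,x^c$ be split, $\pi$ a supercuspidal representation of
$\GL_n(\FF_w)$, and $N\geq1$. There is a relevant cuspidal $\Pi$ such that
$\Pi_w$ is an unramified twist of $\pi$, $\Pi_x$ is supercuspidal, and the
exponents at each infinite place are at least $N$ apart.
\end{lem}

\begin{proof}
Take $\xi$ with sufficiently regular highest weight. We build a function $f$ on
$\G(\A_f)$ with $f(1)\neq0$. At $w$, restrict a matrix coefficient of $\pi^\vee$
to the elements with unit determinant. At $x$, restrict to the units of the
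maximal order the character of a representation with supercuspidal
Jacquet--Langlands transfer. Each of these two functions has nonzero trace on a
single class of irreducible representations modulo unramified twists. On all
other factors take characteristic functions of compact open subgroups. By Theorem
\ref{Clozel}(i), it suffices to arrange $\tr(f|H_\xi)\neq0$; a discrete $\Pi$
with a supercuspidal component is cuspidal.

Consider a complex fixed point $(A,\eta K,\gamma)$ of a double coset in the
support of $f$. The multiplier of $\gamma$ is positive and a unit at every
prime, so it is $1$. Hence $\gamma$ is semisimple on $H_1(A,\QQ)$, with
eigenvalues of absolute value $1$. Its characteristic polynomial has bounded
denominators, so there are finitely many possibilities. Shrinking the subgroup at
one auxiliary prime leaves only $\gamma=1$. Then only the trivial double coset
has fixed points, and $\tr(f|H_\xi)$ is $f(1)\vol(K)\dim\xi$ times the Euler
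characteristic of $X_K(\CC)$. For compact ball quotients this is nonzero, by
Gauss--Bonnet.
\end{proof}

\section{An application of Speh representations}\label{SecSpeh}

From now on, $\mu$ denotes a Hecke character of $\FF$ with $\mu\mu^c=1$ and
components $(z/\bar z)^{1/2}$ at infinity, as in Lemma \ref{Fields}(ii).

\begin{thm}\label{AB}
Every irreducible representation $\pi$ of $\GL_n(F)$ has a parameter
$\sigma(\pi)$. It is effective of dimension $n$, and is the sum of the
parameters of the members of the supercuspidal support of $\pi$.
\end{thm}

\begin{proof}
Write $F=\FF_w$ by Lemma \ref{Fields}(i), and take $\mu$ unramified at $w$. Let
$\pi_0$ be a supercuspidal representation of $\GL_d(F)$, and let $n=ds$. Lemma
\ref{Globalize}, with $N=s$, embeds $\pi_0$ in a cuspidal $\Pi_0$, up to an
unramified twist. By Theorem \ref{Galois}, $\pi_0$ has an effective parameter
$\sigma(\pi_0)$ of dimension $d$.

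Put $e=(d-1)(s-1)$, and let $j$ run over $\frac{s-1}2,\dots,\frac{1-s}2$. The
Langlands quotient $\Pi$ of the product of the $\Pi_0\otimes\mu^e|\cdot|^j$ lies
in the discrete spectrum, \cite{MW}. It is conjugate self-dual, and is a Speh
representation at $x$. Its exponents $a_i+\frac e2+j$ are distinct and lie in
$\frac{n-1}2+\ZZ$. So $\Pi$ is relevant. The characters
$\chi_j=\mu^e|\cdot|^{j+(d-n)/2}$ are algebraic, and comparing Satake parameters
gives
\[
R(\Pi)=\sum_jR(\Pi_0)\otimes\chi_j.
\]
Theorem \ref{Galois} at $w$ now shows that $Z(\pi_0,s)$ has parameter
$\sum_j\sigma(\pi_0|\cdot|^j)$.

So Speh representations have the asserted parameter. By Proposition
\ref{Leibniz}, so do their products. In the Grothendieck group, every
irreducible $\pi$ is an integral combination of such products, all with the same
supercuspidal support as $\pi$, \cite[Corollary 7.5]{Ze}. Having a given
parameter is a linear condition, so we are done.
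\end{proof}

This proves parts (a) and (b) of Theorem \ref{Main}, except that the
multiplicities in $\sigma(\pi)$ are not yet known to be integers.

\begin{prop}\label{Funct}
{\rm (i)} For $n=1$, $\sigma$ is given by class field theory. For all $\pi$ and
all characters $\chi$ we have $\sigma(\pi\otimes\chi)=\sigma(\pi)\otimes\chi$.

{\rm (ii)} If $E/F$ is cyclic of prime degree and $\pi$ is supercuspidal, then
$\sigma(\pi_E)=\sigma(\pi)|_{W_E}$.

{\rm (iii)} If $\Pi$ is relevant and cuspidal, then
$\sigma(\Pi_v)=R(\Pi)|_{W_{\FF_v}}\otimes|\cdot|^{(n-1)/2}$ at every finite
place $v\nmid\ell$.
\end{prop}

\begin{proof}
(i) By \eqref{Satake}, the trivial character has trivial parameter. So it
suffices to prove the second claim, and we may take $\pi$ supercuspidal. Up to
unramified twists, embed $\pi$ in $\Pi$ by Lemma \ref{Globalize}, and $\chi$ in
a character $\tilde\chi$ with $a_v=0$ by Lemma \ref{Fields}(ii). Satake
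parameters show $R(\Pi\otimes\tilde\chi)=R(\Pi)\otimes\tilde\chi$. Restrict this
to $w$.

(ii) Realize $E/F$ as the completion of $\EE/\FF$ at $w$ by Lemma
\ref{Fields}(i). This time let $x$ be a split place that splits completely in
$\EE$, and embed $\pi$ in $\Pi$. Then $\Pi_\EE$ is supercuspidal above $x$,
hence cuspidal and relevant, and $R(\Pi_\EE)$ is the restriction of $R(\Pi)$.
Again restrict to $w$.

(iii) Let $\KK'\not\subset\FF$ be an imaginary quadratic field in which the
primes below $v$ and $x$ split. Both places split in $\FF'=\FF\KK'$, so we can
choose $v'|v$ and $x'|x$ with $v'\neq x',x'^c$. Since $\Pi_x$ is generic, it is
square-integrable. So $\Pi_{\FF'}$ is cuspidal, and relevant for
$(\FF',\KK',x')$. Its Galois representation is the restriction of $R(\Pi)$.
Apply Theorem \ref{Galois} at $v'$.
\end{proof}

\section{Automorphic induction of characters}\label{SecInd}

We follow the method of Harris, \cite{Ha}. Since we do not yet have a local
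bijection, we control the rational multiplicities by finding a simple Frobenius
eigenvalue. This is an elementary analogue of the use of regular Hodge--Tate
weights in \cite[Proposition VII.1.8]{HT}.

First we change the normalization. Let $\Pi$ be cuspidal, with $\Pi_x$
supercuspidal. Assume that its parameter at each infinite place is
$\bigoplus(z/\bar z)^{a_i}$ with distinct integers $a_i$, and that
$\Pi\otimes\eta$ is conjugate self-dual for some character $\eta$ of finite
order. Then $\Pi\otimes\eta\mu^{n-1}$ is relevant, and we put
\[
S(\Pi)=R(\Pi\otimes\eta\mu^{n-1})\otimes\eta^{-1}\mu^{1-n}|\cdot|^{(n-1)/2}.
\]
The last character is algebraic. So $S(\Pi)$ is effective, and by Proposition
\ref{Funct},
\begin{equation}\label{LG}
S(\Pi)|_{W_{\FF_v}}=\sigma(\Pi_v)\qquad(v\nmid\ell).
\end{equation}

We say that $\Pi$ \emph{matches} a representation $\Sigma$ of the global Weil
group if the two correspond at the infinite places and at almost all finite
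places.

\begin{thm}\label{Induction}
Let $\LL/\FF$ be a Galois CM extension with a single place above the split place
$x\nmid\ell$. Let $\EE$ be an intermediate field, $\chi$ a Hecke character of
$\EE$ with $\chi\chi^c=1$, and $\Sigma=\Ind_{W_\EE}^{W_\FF}\chi$. Assume:

{\rm (i)} $\chi_\infty=\prod_{\nu:\EE\to\CC}\nu^{a_\nu}$ with integers $a_\nu$,
and $a_\nu\neq a_{\nu'}$ if $\nu\neq\nu'$ agree on $\FF$;

{\rm (ii)} the restriction of $\Sigma$ to $W_{\LL_x}$ is multiplicity free.

\noindent Then $\Sigma$ is matched by a cuspidal $\Pi$ with $\Pi_x$
supercuspidal. Any such $\Pi$ satisfies $\sigma(\Pi_v)=\Sigma_v$ at all finite
places $v\nmid\ell$.
\end{thm}

\begin{proof}
As $\chi$ is algebraic, we may also view $\Sigma$ as an $\ell$-adic
representation. It is irreducible by (ii) and Mackey's criterion. A matching
$\Pi$ is conjugate self-dual by strong multiplicity one, and $S(\Pi)=\Sigma$ by
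Chebotarev. So the last assertion follows from \eqref{LG}.

We prove existence by induction on $[\LL:\FF]$; for $\LL=\FF$ take $\Pi=\chi$.
The group $\Gal(\LL/\FF)$ is a local Galois group, hence solvable. Choose
$\FF'\subset\LL$ cyclic of prime degree over $\FF$, and let $\Delta$ be the
group of characters of $\Gal(\FF'/\FF)$.

Suppose that $\FF'\subset\EE$. By induction,
$\Sigma'=\Ind_{W_\EE}^{W_{\FF'}}\chi$ is matched by some $\Pi'$, and the
conjugates of $\Sigma'$ are matched by those of $\Pi'$. The conjugates of
$\Sigma'_x$ are distinct by (ii), so those of $\Pi'_x$ are distinct. Let $\Pi$
be the automorphic induction of $\Pi'$. It matches $\Sigma$ by (B2). The base
change of $\Pi_x$ is supported on a single orbit without repetitions, so $\Pi_x$
is supercuspidal by (B1).

Suppose now that $\FF'\not\subset\EE$. Then $\Sigma'=\Sigma|_{W_{\FF'}}$ is
induced from a character of $\EE\FF'$ that satisfies (i) and (ii). So it is
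irreducible, and is matched by some $\Pi'$. By strong multiplicity one, $\Pi'$
is Galois-invariant, so $\Pi'=\Pi_{\FF'}$ with $\Pi$ cuspidal. Then $\Pi_x$ is
supercuspidal, $\Pi$ corresponds to $\Sigma$ at infinity, and
$(\Pi^\vee)^c\cong\Pi\otimes\delta$ for some $\delta\in\Delta$.

Since $\FF'$ is CM, $\delta=\delta_0\circ N_{\FF/\FF_0}$ for a character
$\delta_0$ of the profinite group $\A_{\FF_0,f}^\times/\overline{\FF_0^\times}$.
This group injects into the corresponding group for $\FF$, because the units of
$\FF_0$ have finite index in those of $\FF$. Extend $\delta_0$ to a character
$\eta$ of the larger group. Then $\eta$ has finite order and
$\eta\eta^c=\delta$, so $\Pi\otimes\eta$ is conjugate self-dual. Thus $S(\Pi)$
is defined. It is effective and restricts to the irreducible $\Sigma'$, so
\[
S(\Pi)=\sum_{\delta\in\Delta}c_\delta\,\Sigma\otimes\delta,\qquad
c_\delta\geq0,\quad\sum c_\delta=1.
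\]
It suffices to show that the $c_\delta$ are integers, for then a twist of $\Pi$
by $\Delta$ matches $\Sigma$.

By Chebotarev there is a place $v_1$ of $\EE$, of degree one over a prime
$p'\neq\ell$, that is inert in $\EE\FF'$, with all our data unramified above
$p'$. The place $v$ of $\FF$ below it is inert in $\FF'$. Among the embeddings of
$\EE$ extending $\FF\subset\CC$, let $\nu_1$ be the one with the largest
$a_\nu$. Extend the $p'$-adic valuation to $\bar\QQ\subset\CC$ so that $\nu_1$
induces $v_1$.

A place $v_j$ of $\EE$ of degree $d_j$ over $v$ is induced by $d_j$ embeddings
$\nu$, all extending $\FF\subset\CC$. It contributes to $\Sigma(\Frob_v)$ the
$d_j$-th roots of $\chi(\Frob_{v_j})$ as eigenvalues. Evaluating $\chi$ on a
generator of a power of $v_j$ shows that these have valuation
$-\frac1{d_j}\sum a_\nu$, summed over those embeddings. By (i), the eigenvalue
$\alpha=\chi(\Frob_{v_1})$ therefore has strictly smaller valuation than all the
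others. The $\delta(\Frob_v)$ are distinct roots of unity, so
$\alpha\,\delta(\Frob_v)$ has multiplicity exactly $c_\delta$ in $S(\Pi)$. But
the eigenvalues of $\Frob_v$ on $S(\Pi)$ are the Satake parameters of $\Pi_v$,
whose multiplicities are integers.
\end{proof}

\section{Bijectivity and local factors}\label{SecEnd}

Let $\mathcal{A}_F$ be the free abelian group on the supercuspidal
representations of all $\GL_n(F)$. Give $\mathcal{A}_F$ and $\mathcal{G}_F$ the
scalar products for which supercuspidal, respectively irreducible,
representations are orthonormal. Fix a nontrivial additive character $\psi$ of
$F$, and put
\[
\gamma(\pi\times\pi',s)=\epsilon(\pi\times\pi',s,\psi)\,
L(\pi^\vee\times\pi'^\vee,1-s)/L(\pi\times\pi',s).
\]
For generic representations, $\gamma$ is bimultiplicative in the supercuspidal
supports, \cite[Theorem 3.1]{JPSS}. We extend it, along with $\sigma$, duals and
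central characters, to $\mathcal{A}_F$. For supercuspidal $\pi$, $\pi'$ one has,
\cite[Proposition 8.1]{JPSS},
\begin{equation}\label{Lfactor}
L(\pi\times\pi'^\vee,s)=\prod_\chi(1-\chi(\varpi)q^{-s})^{-1},
\end{equation}
where $\chi$ runs over the unramified characters with
$\pi\cong\pi'\otimes\chi$. So for $a,b\in\mathcal{A}_F$, the order of
$\gamma(a\times b^\vee,s)$ at $s=k$ is
$\langle a|\cdot|^k,b\rangle-\langle a|\cdot|^{k-1},b\rangle$, and
\begin{equation}\label{Scalar}
\langle a,b\rangle=\sum_{k\leq0}\ord_{s=k}\gamma(a\times b^\vee,s).
\end{equation}
Both formulas also hold in $\mathcal{G}_F$, by Schur's lemma.

We use one more known result, \cite[Section 4]{He86},
\cite[Corollary 2.4]{He00}. \emph{If cuspidal representations $\Pi$, $\Pi'$ match
unitary representations $\Sigma$, $\Sigma'$ of $W_\FF$, then
$\gamma(\Pi_w\times\Pi'_w,s)=\gamma(\Sigma_w\otimes\Sigma'_w,s)$ at every finite
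place $w$.} It is proved by dividing the two functional equations, after a twist
that is unramified at $w$ and highly ramified at the other exceptional places.

\begin{prop}\label{Surj}
Let $\rho_1$, $\rho_2$ be irreducible representations of $W_F$. There are
supercuspidal $\pi_1$, $\pi_2$ with $\sigma(\pi_i)=\rho_i$, with central
characters $\det\rho_i$, and with
$\gamma(\pi_1\times\pi_2,s)=\gamma(\rho_1\otimes\rho_2,s)$.
\end{prop}

\begin{proof}
Each $\rho_i$ is an unramified twist of a representation with finite image. By
Brauer's theorem, both are integral combinations of finitely many
representations $\Ind_{W_{E_j}}^{W_F}\chi_j$, where the $\chi_j$ are characters
and the $E_j$ lie in one finite Galois extension $L/F$. Choose $\LL/\FF$, $w$,
$x$ by Lemma \ref{Fields}(i), and let $\EE_j\subset\LL$ correspond to $E_j$ at
$w$.

By Lemma \ref{Fields}(ii), choose a Hecke character of $\EE_j$ that agrees with
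$\chi_j$ on the units at $w$, and has distinct positive integers as its $a_v$. We
can also arrange condition (ii) of Theorem \ref{Induction}. Indeed, write
$E\subset L$ for the completions at $x$. We need a character $\lambda$ of
$\cO_E^\times$ such that $\lambda\circ N_{L/E}$ is fixed by no
$g\in\Gal(L/F)\smallsetminus\Gal(L/E)$. For each such $g$, the map
$z\mapsto N_{L/E}(gz/z)$ on $\cO_L^\times$ has infinite image, as its derivative
$\mathrm{Tr}_{L/E}\circ(g-1)$ is nonzero. So the $\lambda$ that fail for $g$
form a subgroup of infinite index, and finitely many such subgroups do not cover
a group.

Theorem \ref{Induction} now gives cuspidal $\Pi_j$ matching the induced
representations $\Sigma_j$, with $\sigma(\Pi_{j,w})=\Sigma_{j,w}$. The latter is
an unramified twist of $\Ind\chi_j$. The central character of $\Pi_j$ is
$\det\Sigma_j$, since these agree at almost all places. Undo the unramified
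twists, pass to supercuspidal supports, and form the combinations given by
Brauer's theorem. We get $\pi_1,\pi_2\in\mathcal{A}_F$ with all the stated
properties, and also with
$\gamma(\pi_i\times\pi_i^\vee,s)=\gamma(\rho_i\otimes\rho_i^\vee,s)$. By
\eqref{Scalar}, $\langle\pi_i,\pi_i\rangle=1$, so $\pm\pi_i$ is supercuspidal.
The sign is $+$ because $\sigma(\pi_i)$ has positive dimension.
\end{proof}

For each irreducible $\rho$, choose a supercuspidal $\pi_\rho$ with
$\sigma(\pi_\rho)=\rho$.

\begin{prop}\label{Inj}
If $\pi$ is supercuspidal and the irreducible representation $\rho$ occurs in
$\sigma(\pi)$, then $\pi\cong\pi_\rho$.
\end{prop}

\begin{proof}
The representation $\rho$ becomes unramified after a finite tower of cyclic
extensions of prime degree. We use induction on the least length of such a
tower, for all $F$ at once. If the length is zero, $\rho$ is an unramified
character. Then $n=1$ by Proposition \ref{Inertia}, and Proposition
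\ref{Funct}(i) applies.

Otherwise let $E/F$ be the first step of a shortest tower, and let $\rho'$ be an
irreducible constituent of $\rho|_{W_E}$. By Proposition \ref{Funct}(ii) and
effectivity, $\rho'$ occurs in both $\sigma(\pi_E)$ and $\sigma((\pi_\rho)_E)$.
By Theorem \ref{AB} and induction, $\pi_{\rho'}$ lies in the supports of both
$\pi_E$ and $(\pi_\rho)_E$. So (B1) gives $\pi\cong\pi_\rho\otimes\delta$ for a
character $\delta$ of $\Gal(E/F)$. Then $\sigma(\pi)=\rho\otimes\delta$, and
hence $\rho\cong\rho\otimes\delta$.

If $\delta=1$ we are done. If not, $\rho|_{W_E}$ is reducible, so
$(\pi_\rho)_E\not\cong\pi_{\rho'}$. Thus $(\pi_\rho)_E$ is not supercuspidal,
and (B1) gives $\pi_\rho\otimes\delta\cong\pi_\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\pi$ be supercuspidal. Some irreducible $\rho$ occurs in $\sigma(\pi)$. By
Proposition \ref{Inj}, $\pi\cong\pi_\rho$ and $\sigma(\pi)=\rho$. So $\sigma$
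and $\rho\mapsto\pi_\rho$ are mutually inverse, which proves (c). In particular
all multiplicities in Theorem \ref{AB} are integers, and that theorem gives (a)
and (b).

For (d), twists are covered by Proposition \ref{Funct}(i). Since $\sigma$ is
bijective, Proposition \ref{Surj} covers central characters and the
$\gamma$-factors of all pairs. Taking $\rho_2=\rho_1^\vee$ there, \eqref{Scalar}
gives $\langle\pi_1,\pi_2^\vee\rangle=1$, so $\sigma$ respects duals. Now
\eqref{Lfactor} shows that it preserves $L$-factors of pairs, and therefore also
$\epsilon$-factors. These properties characterize the correspondence,
\cite{He93}.
\end{proof}

\end{document}
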